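\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\setlist[enumerate]{label=\textup{(\arabic*)}}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}

\title{Growth of Approximate Groups in Finitely Generated Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(G\) be any finitely generated group, and let \(A\subseteq G\) satisfy \(A^2\subseteq AX\) for a finite set \(X\). We show that either \(A\) has positive exponential growth in \(G\), or \(A\) lies in finitely many cosets of an amenable subgroup commensurated by \(\langle A\rangle\). For approximate groups this subgroup can be taken locally of subexponential growth. This extends to all ambient groups a dichotomy proved by Saks and Yehuda for hyperbolic groups.

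If \(\langle A\rangle\) is acylindrically hyperbolic and some product of elements of \(A\) is a generalized loxodromic, we also show that the growth rate \(\omega\) of \(A\) exists and that
\[
        |A\cap B_n|\le Ce^{\omega n}.
\]
In particular, acylindrically hyperbolic groups have purely exponential growth with respect to every finite generating set. For mapping class groups this answers a question of Ding and Yang.
\end{abstract}
\maketitle

\section{Introduction}

By the work of Hrushovski and of Breuillard--Green--Tao, a finite approximate group is covered by boundedly many cosets of a finite-by-nilpotent subgroup \cite{Hru,BGT}. Infinite approximate groups are far more varied, but one may hope for structure when the set is asymptotically small. Saks and Yehuda \cite{SY} recently found such structure inside hyperbolic groups. The first aim of this paper is to remove every assumption on the ambient group. The second is to obtain the optimal upper bound for the counting function in the presence of negative curvature.

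Fix a group \(G\) with a finite symmetric generating set. Write \(|g|\) for the word length and \(B_n\) for the ball of radius \(n\) about \(1\). A non-empty set \(A\subseteq G\) is an \emph{approximate semigroup} if
\[
        A^2\subseteq AX
\]
for some finite \(X\subseteq G\), and an \emph{approximate group} if moreover \(1\in A=A^{-1}\). We consider two questions.
\begin{itemize}
\item What is the structure of \(A\) if it fails to have \emph{positive exponential growth}, that is, if
\(\liminf_n\frac1n\log|A\cap B_n|=0\)?
\item When does the \emph{growth rate} \(\omega(A)=\lim_n\frac1n\log|A\cap B_n|\) exist, and how large can \(|A\cap B_n|\) be compared with \(e^{\omega(A)n}\)?
\end{itemize}

For hyperbolic \(G\), the answer of \cite[Theorem~1.1]{SY} to the first question is that an infinite approximate semigroup without positive exponential growth generates a virtually cyclic group. Our main result answers it for every \(G\). Recall that \(H\le\Gamma\) is \emph{commensurated} by \(\Gamma\) if \(H\cap gHg^{-1}\) has finite index in \(H\) for all \(g\in\Gamma\).

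\begin{theorem}[General growth dichotomy]\label{thm:main}
Let \(G\) be a finitely generated group and let \(A\subseteq G\) be an approximate semigroup. Then at least one of the following holds:
\begin{enumerate}
\item \(A\) has positive exponential growth in \(G\);
\item \(A\) is contained in finitely many left cosets of an amenable subgroup \(H\le\langle A\rangle\) which is commensurated by \(\langle A\rangle\).
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:classes}
Let \(A\) be an infinite approximate semigroup in a finitely generated group. Then \(A\) has positive exponential growth if \(\langle A\rangle\) is acylindrically hyperbolic, or if \(\langle A\rangle\) embeds in \(\mathrm{GL}_d(\C)\) and has no infinite solvable normal subgroup.
\end{corollary}

A subgroup of a hyperbolic group is virtually cyclic or acylindrically hyperbolic, so the corollary contains the dichotomy of \cite{SY}. For symmetric sets, amenability can be replaced by a growth estimate.

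\begin{theorem}[Approximate groups of slow growth]\label{thm:sym}
Let \(A\) be an approximate group in a finitely generated group \(G\), without positive exponential growth. Then the subgroup \(H\) in Theorem~\ref{thm:main} can be chosen so that, for every finite \(S\subseteq H\), there is an integer \(C\) with
\[
        |S^n|\le Cn^C\,|A\cap B_{Cn}|\qquad(n\ge1).
\]
In particular, every finitely generated subgroup of \(H\) has subexponential growth. If \(|A\cap B_n|\) is polynomially bounded, then \(H\) is locally virtually nilpotent.
\end{theorem}

It is tempting to expect that \(H\) can even be taken of subexponential growth in the metric of \(G\), which would reduce the whole subject to subgroups. This is false. In Proposition~\ref{prop:example} we give an approximate group of at most quadratic growth which generates \(G\), and which is not covered by finitely many cosets of any such subgroup.

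The closest earlier result to these theorems is Machado's structure theorem for amenable approximate subgroups \cite{Mac}. It rests on the locally compact models of Hrushovski \cite{Hru} and Massicot--Wagner \cite{MW}, and for symmetric sets our proof of Theorem~\ref{thm:main} follows the same route: an invariant measure, a locally compact model, and a Tits alternative. Those constructions start from a symmetric set. The main difficulty here is that \(A^2\subseteq AX\) gives no evident control of products such as \(AA^{-1}A\). We overcome it by showing that ball densities are invariant on both sides, and by passing back and forth between left and right coverings. Geometric approaches to infinite approximate groups can be found in \cite{CHT,Wea}.

We turn to the second question. An element of a group \(\Gamma\) is a \emph{generalized loxodromic} if it is loxodromic for some acylindrical action of \(\Gamma\) on a hyperbolic space. A group is acylindrically hyperbolic if it has such an element and is not virtually cyclic \cite{Osin}.

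\begin{theorem}[Growth rates and the optimal upper bound]\label{thm:rate}
Let \(A\) be an approximate semigroup in a finitely generated group \(G\). Suppose that \(\langle A\rangle\) is not virtually cyclic and that some power \(A^k\) contains a generalized loxodromic element of \(\langle A\rangle\). Then \(\omega(A)\) exists, and there is \(C>0\) such that
\[
        |A\cap B_n|\le Ce^{\omega(A)n}\qquad(n\ge0).
\]
In particular, \(\omega(A)>0\) if \(A\) is infinite.
\end{theorem}

The hypothesis holds for every approximate group that generates an acylindrically hyperbolic group. It also holds for every approximate semigroup in a hyperbolic group with \(\langle A\rangle\) not virtually cyclic. Indeed, a semigroup of torsion elements is a group, and torsion subgroups of hyperbolic groups are finite. Taking \(A=G\), and using submultiplicativity for the lower bound, we obtain the following.

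\begin{corollary}[Purely exponential growth]\label{cor:pure}
For every finitely generated acylindrically hyperbolic group \(G\) and every finite generating set, there is \(C>0\) such that
\[
        e^{\omega(G)n}\le|B_n|\le Ce^{\omega(G)n}\qquad(n\ge0).
\]
\end{corollary}

Saks and Yehuda prove that \(\omega(A)\) exists when the ambient group has their large product growth property. That property fails in some acylindrically hyperbolic groups, such as \((\Z/2\wr\Z)*\Z\), whose balls contain exponentially large finite subgroups. For subgroups containing a generalized loxodromic, the existence of the rate is due to Schesler \cite{Sch}. Purely exponential growth is due to Coornaert \cite{Coo} for hyperbolic groups, and to Yang \cite{Yang} when the Cayley graph has a strongly contracting element. Ding and Yang \cite{DY} recently obtained the bound \(e^{\omega n+o(n)}\) for the subgroups above, with an effective error term, and the bound \(n^de^{\omega n}\) for mapping class groups. They ask whether mapping class groups have purely exponential growth, and Corollary~\ref{cor:pure} shows that they do.

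Theorem~\ref{thm:rate} comes from a statement about arbitrary finite sets, in which no word metric appears.

\begin{theorem}[Free semigroups from finite sets]\label{thm:free}
Let \(\Gamma\) be a group, not virtually cyclic, acting acylindrically on a hyperbolic space. Let \(M\) be a subsemigroup which generates \(\Gamma\) as a group and contains a loxodromic element. Then there are a finite set \(F\subseteq M\) and \(c>0\) with the following property. For every finite non-empty \(U\subseteq\Gamma\) there are \(f\in F\) and \(U'\subseteq U\) such that \(|U'|\ge c|U|\) and \(U'f\) freely generates a free semigroup.
\end{theorem}

The counting idea in the proof is a variant of the count of forbidden words of Fujiwara and Sela \cite{FS}, which Fujiwara \cite{Fuj} carried over to acylindrical actions. It is also related to the supporting hyperplane lemmas of Hutchcroft \cite{Hut} and Choi--Seo \cite{CS}. What we need, and prove, is a version for all finite sets with the connector \(f\) taken from a prescribed semigroup. Such a connector lies in a fixed power of \(A\), so the small-doubling relation absorbs it.

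Two points remain open for non-symmetric sets. We do not know whether Theorem~\ref{thm:sym} holds for approximate semigroups. This is related to Grigorchuk's question on the growth of the group of quotients of a semigroup of subexponential growth \cite{Gri}. Nor do we know whether the hypothesis on \(A^k\) in Theorem~\ref{thm:rate} can be dropped when \(\langle A\rangle\) is acylindrically hyperbolic.

\section{Preliminaries for the general dichotomy}

\subsection{Approximate semigroups and their powers}
For a subset \(U\) of a group, \(U^k\) is the set of products of \(k\) elements of \(U\), and \(U^{-k}=(U^k)^{-1}\). Given an approximate semigroup \(A\), we write \(\Gamma=\langle A\rangle\).

Adding \(1\) to \(A\) changes the counting function by at most one and affects none of our statements. Elements of \(X\) outside \(\Gamma\) can be discarded. We therefore assume from now on that \(1\in A\) and \(1\in X\subseteq\Gamma\), and we put
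\[
 K=|X|,\qquad r_X=\max_{x\in X}|x|,\qquad A_n=A\cap B_n,\qquad
 \omega_-(A)=\liminf_{n\to\infty}\frac{\log|A_n|}{n}.
\]
Induction on \(k\) gives \(A^k\subseteq AX^k\), and hence
\begin{equation}\label{eq:powers}
        |A^k\cap B_n|\le K^k\,|A_{n+kr_X}|.
\end{equation}

\begin{proposition}\label{prop:count}
Let \(k,r\ge1\) be integers. If a non-empty set \(W\subseteq A^k\cap B_r\) satisfies \(|W^n|=|W|^n\) for all \(n\ge1\), then
\[
        \omega_-(A)\ge\frac{\log|W|-k\log K}{r+kr_X}.
\]
\end{proposition}

\begin{proof}
We have \(W^n\subseteq A^{kn}\cap B_{rn}\), so \eqref{eq:powers} gives \(|A_{n(r+kr_X)}|\ge(|W|/K^k)^n\). The claim follows because \(|A_m|\) is non-decreasing in \(m\).
\end{proof}

\subsection{Amenability and Lie groups}
Let \(\lambda\) be the left regular representation of \(\Gamma\). We use three known theorems.

\begin{theorem}[Kesten \cite{Kes}]\label{thm:kesten}
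A finite symmetric set \(S\subseteq\Gamma\) generates an amenable group if \(\|\sum_{s\in S}\lambda(s)\|=|S|\). If \(s,t\) freely generate a free group, then
\[
        \|\lambda(s)+\lambda(s^{-1})+\lambda(t)+\lambda(t^{-1})\|=2\sqrt3.
\]
\end{theorem}

\begin{theorem}[Gleason--Yamabe; see \cite{Tao}]\label{thm:GY}
Let \(L\) be a locally compact group and \(O\) a neighborhood of the identity. There are an open subgroup \(L_1\le L\) and a compact normal subgroup \(N\) of \(L_1\) such that \(N\subseteq O\) and \(L_1/N\) is a connected Lie group.
\end{theorem}

\begin{theorem}[Breuillard--Gelander {\cite[Theorem~1.2]{BG03}}]\label{thm:BG}
Let \(Q\) be a connected real Lie group in which \([Q,Q]\) is dense. Then every dense subgroup of \(Q\) contains a dense free subgroup.
\end{theorem}

\begin{corollary}\label{cor:BG}
Let \(\Delta\) be a dense subgroup of a connected non-solvable Lie group \(Q\). Then every neighborhood of the identity contains two elements of \(\Delta\) that freely generate a free group.
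\end{corollary}

\begin{proof}
Put \(Q_0=Q\) and \(Q_{i+1}=\overline{[Q_i,Q_i]}\). These connected groups stabilize at a non-trivial group \(Q_\infty\), and by induction \(\Delta\cap Q_i\) is dense in \(Q_i\). By Theorem~\ref{thm:BG}, \(\Delta\) contains a free group \(\Phi\) which is a dense subgroup of \(Q_\infty\). Since \(Q_\infty\) is non-abelian, so is \(\Phi\). Since \(Q_\infty\) is connected, \(\Phi\) is generated by its intersection with any neighborhood of the identity. This intersection therefore contains two non-commuting elements. In a free group, two such elements are a basis of the subgroup they generate.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Strategy for the proof of Theorem~\ref{thm:main}}
Throughout this section \(\omega_-(A)=0\). Suppose for a moment that \(A\) is a commensurated subgroup together with finitely many further elements. Then \(\Gamma\) acts on the cosets of that subgroup, and its closure in the permutation group is locally compact. In general there are no cosets to act on, and we use a Hilbert space of functions on \(\Gamma\) in their place. Unitary groups carry the strong operator topology.

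\begin{lemma}[Main lemma]\label{lem:main}
There are a unitary representation \(\pi\) of \(\Gamma\) on a separable Hilbert space \(\cH_0\), and a vector \(\xi\in\cH_0\) with \(\|\xi\|\ge1\), such that:
\begin{enumerate}
\item \(\|\sum_{s\in S}\pi(s)\|\le\|\sum_{s\in S}\lambda(s)\|\) for every finite \(S\subseteq\Gamma\);
\item \(\pi(A)\) is relatively compact in the unitary group \(U(\cH_0)\);
\item if \(\|\pi(g)\xi-\xi\|<1\), then \(g\in A^2A^{-2}\).
\end{enumerate}
\end{lemma}

Parts (2) and (3) produce a locally compact group, and part (1) forces its connected part to be amenable. The latter step follows an idea of Carri\`ere and Ghys \cite{CG}.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:main}]
Let \(L\) be the closure of \(\pi(\Gamma)\) in \(U(\cH_0)\), and set
\[
        O=\{u\in L:\|u\xi-\xi\|<1\}.
\]
This is a symmetric open neighborhood of the identity. The set \(\pi(\Gamma)\cap O\) is dense in \(O\). By (3) it lies in \(\pi(A^2A^{-2})\), which is relatively compact by (2). Hence \(L\) is locally compact. Take \(L_1\) and \(N\subseteq O\) from Theorem~\ref{thm:GY}, and put
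\[
        Q=L_1/N,\qquad H=\pi^{-1}(L_1).
\]
The induced homomorphism \(q:H\to Q\) has dense image.

The compact set \(\overline{\pi(A)}\) meets finitely many cosets of the open subgroup \(L_1\). So \(A\) meets finitely many left cosets of \(H\).

If \(L_2\) is an open subgroup of \(L_1\), then \(L_2N=L_1\) because \(Q\) is connected, and \([N:N\cap L_2]<\infty\) because \(N\) is compact. Thus \([L_1:L_2]<\infty\). Applying this to \(L_2=L_1\cap\pi(g)L_1\pi(g)^{-1}\) shows that \(H\) is commensurated by \(\Gamma\).

It remains to see that \(H\) is amenable. Let \(\eta=\int_Nu\xi\,du\), with respect to the Haar probability measure. This vector is \(N\)-invariant, and it is non-zero since \(\|\eta-\xi\|<1\le\|\xi\|\). Every element of \(\ker q\) fixes \(\eta\). By (1) and Theorem~\ref{thm:kesten}, every finitely generated subgroup of \(\ker q\) is amenable, and therefore so is \(\ker q\).

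The function \(u\mapsto\|u\eta-\eta\|\) descends to a continuous function on \(Q\). If \(Q\) were not solvable, Corollary~\ref{cor:BG} would give \(s,t\in H\) that freely generate a free group and move \(\eta\) by less than \(\|\eta\|/10\). Then
\[
        \|\pi(s)+\pi(s^{-1})+\pi(t)+\pi(t^{-1})\|\ge3.6>2\sqrt3,
\]
contrary to (1) and Theorem~\ref{thm:kesten}. Hence \(Q\) is solvable, and \(H\) is amenable.
\end{proof}

\subsection{A measure invariant on both sides}
For every \(j\ge1\) there is \(n_j\ge j\) with
\[
        |A_{n_j+j}|\le(1+1/j)\,|A_{n_j-j}|,
\]
since otherwise \(A\) would have positive exponential growth. Let \(\mathcal R\) be the family of subsets of \(\Gamma\) contained in \(FAF\) for some finite \(F\subseteq\Gamma\). It contains every \(A^k\), and it is closed under subsets, finite unions and translations on either side. If \(E\subseteq FAF\), \(F\subseteq B_r\) and \(j\ge s+2r\), then
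\begin{equation}\label{eq:annulus}
 |E\cap B_{n_j}|\le2|F|^2|A_{n_j}|,\qquad
 |E\cap(B_{n_j+s}\setminus B_{n_j-s})|\le\frac{|F|^2}{j}\,|A_{n_j}|.
\end{equation}
Fix a non-principal ultrafilter \(\mathcal U\), and define
\[
        \mu(E)=\lim_{j\to\mathcal U}\frac{|E\cap B_{n_j}|}{|A_{n_j}|}\qquad(E\in\mathcal R).
\]
Then \(\mu\) is finite-valued and finitely additive, and \(\mu(A)=1\). Both \(gB_n\) and \(B_ng\) lie between \(B_{n-|g|}\) and \(B_{n+|g|}\). So \eqref{eq:annulus} shows that \(\mu\) is invariant under left and right translation by \(\Gamma\).

We need Ruzsa's covering argument on each side. For \(D\in\mathcal R\), put
\[
        \operatorname{St}(D)=\{g\in\Gamma:\mu(gD\cap D)>0\}\subseteq DD^{-1}.
\]

\begin{lemma}[Covering]\label{lem:cover}
If \(D\subseteq A\), \(\mu(D)>0\) and \(k\ge1\), then there are finite sets \(F,F'\) with
\[
        A^k\subseteq F\operatorname{St}(D),\qquad A^k\subseteq D^{-1}DF'.
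\]
\end{lemma}

\begin{proof}
The sets \(fD\), for \(f\in A^k\), have measure \(\mu(D)\) and lie in \(A^{k+1}\), which has finite measure. So there is a finite maximal set \(F\subseteq A^k\) for which the sets \(fD\), \(f\in F\), have pairwise null intersections. For every \(a\in A^k\) some \(f\in F\) has \(\mu(aD\cap fD)>0\), and then \(f^{-1}a\in\operatorname{St}(D)\). The same argument with the sets \(Df\) gives the second inclusion.
\end{proof}

Let \(\cH\) be the Hilbert space obtained from the finite linear combinations of the functions \(\mathbf 1_E\), \(E\in\mathcal R\), by dividing out null functions and completing in the norm \((\int|\varphi|^2d\mu)^{1/2}\). The group \(\Gamma\) acts unitarily on \(\cH\) by \(g\mathbf 1_E=\mathbf 1_{gE}\).

\subsection{Vectors with totally bounded orbits}
The next lemma is a limiting form of an argument of Sanders \cite{San}; see also \cite{MW}.

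\begin{lemma}\label{lem:vector}
There is \(\xi\in\cH\) with \(\|\xi\|\ge1\) such that \(A\xi\) is totally bounded, and \(\langle g\xi,\xi\rangle=0\) for all \(g\notin A^2A^{-2}\).
\end{lemma}

\begin{proof}
For non-empty \(D\subseteq A\) we have \(1\le\mu(DA)\le\mu(A^2)\). Put \(D_0=A\). Inductively choose \(D_n\subseteq D_{n-1}\) of positive measure so that \(\mu(D_nA)\) is within \(1/n\) of its infimum over all such subsets. Then
\begin{equation}\label{eq:minimal}
 \mu(DA)\ge\mu(D_nA)-1/n\qquad\text{whenever }D\subseteq D_n,\ \mu(D)>0.
\end{equation}
Let \(\xi_n=\mathbf 1_{D_nA}\). By \eqref{eq:minimal}, \(\|\xi_m-\xi_n\|^2\le1/n\) for \(m\ge n\). So \(\xi_n\) converges to a vector \(\xi\) with \(\|\xi\|\ge1\) and \(\|\xi-\xi_n\|^2\le1/n\).

Let \(g\in\operatorname{St}(D_n)\) and \(D=gD_n\cap D_n\). Since \(DA\subseteq gD_nA\cap D_nA\), inequality \eqref{eq:minimal} gives \(\|g\xi_n-\xi_n\|^2\le2/n\). Hence \(\|g\xi-\xi\|<4/\sqrt n\). By Lemma~\ref{lem:cover}, \(A\xi\) is covered by finitely many balls of radius \(4/\sqrt n\), for every \(n\).

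Finally, if \(g\notin A^2A^{-2}\) then \(gA^2\cap A^2=\emptyset\), so \(\langle g\xi_n,\xi_n\rangle=0\) for all \(n\).
\end{proof}

So far only positive words are under control. The following lemma brings in the inverses, and it is here that right invariance is used.

\begin{lemma}[Changing sides]\label{lem:sides}
For \(\eta\in\cH\), the following are equivalent:
\begin{enumerate}
\item \(A\eta\) is totally bounded;
\item \(A^{-1}\eta\) is totally bounded;
\item \(A^k\eta\) is totally bounded for every \(k\ge1\).
\end{enumerate}
The vectors with these properties form a closed \(\Gamma\)-invariant subspace \(\cH_c\).
\end{lemma}

\begin{proof}
Let \(V_\varepsilon=\{g\in\Gamma:\|g\eta-\eta\|<\varepsilon\}\). This set is symmetric, and \(V_\varepsilon^2\subseteq V_{2\varepsilon}\). For \(E\subseteq\Gamma\), the set \(E\eta\) is totally bounded exactly when \(E\) is covered by finitely many left translates of each \(V_\varepsilon\). The same holds for \(E^{-1}\eta\) and right translates.

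Assume (1). Then some set \(D=A\cap fV_\varepsilon\) has positive measure, and \(D^{-1}D\subseteq V_{2\varepsilon}\). Lemma~\ref{lem:cover} gives \(A\subseteq V_{2\varepsilon}F'\), which proves (2). Assume (2). Then some set \(D=A\cap V_\varepsilon f\) has positive measure, and \(DD^{-1}\subseteq V_{2\varepsilon}\). Lemma~\ref{lem:cover} gives \(A^k\subseteq FV_{2\varepsilon}\), which proves (3). Clearly (3) implies (1).

Condition (1) defines a closed linear subspace. Let \(\eta\in\cH_c\) and \(a\in A\). Since \(Aa\eta\subseteq A^2\eta\), we have \(a\eta\in\cH_c\). Since
\[
        A^{-1}a^{-1}\eta=(aA)^{-1}\eta\subseteq X^{-1}A^{-1}\eta,
\]
the vector \(a^{-1}\eta\) satisfies (2), so it too lies in \(\cH_c\).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}
\begin{proof}
Take \(\xi\) from Lemma~\ref{lem:vector}. Let \(\cH_0\) be the closed linear span of \(\Gamma\xi\), and let \(\pi\) be the action of \(\Gamma\) on it. The space \(\cH_0\) is separable, and \(\cH_0\subseteq\cH_c\) by Lemma~\ref{lem:sides}.

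For (1), let \(T=\sum_{s\in S}\lambda(s)\), viewed as an operator on all functions on \(\Gamma\). For a finite linear combination \(\varphi\) of indicators of sets in \(\mathcal R\), put
\[
        \varphi_j=|A_{n_j}|^{-1/2}\varphi\,\mathbf 1_{B_{n_j}}\in\ell^2(\Gamma).
\]
Then \(\|\varphi\|_{\cH}=\lim_{\mathcal U}\|\varphi_j\|_2\). If \(S\subseteq B_r\), the functions \((T\varphi)_j\) and \(T\varphi_j\) agree outside \(B_{n_j+r}\setminus B_{n_j-r}\). They are supported in a fixed member of \(\mathcal R\) and are \(O(|A_{n_j}|^{-1/2})\) pointwise. By \eqref{eq:annulus}, \(\|(T\varphi)_j-T\varphi_j\|_2\to0\). Hence \(\|T\varphi\|_{\cH}\le\|T\|_{\ell^2\to\ell^2}\|\varphi\|_{\cH}\), which gives (1).

For (2), take a sequence \((a_n)\) in \(A\). By Lemma~\ref{lem:sides} and a diagonal argument over a countable dense subset of \(\cH_0\), there is a subsequence along which both \(\pi(a_n)\) and \(\pi(a_n)^{-1}\) converge strongly. The two limits are mutually inverse isometries, so they are unitary. As \(U(\cH_0)\) is metrizable, (2) follows.

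For (3), if \(g\notin A^2A^{-2}\) then \(\|g\xi-\xi\|=\sqrt2\,\|\xi\|>1\).
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
Suppose that \(\omega_-(A)=0\), and take \(H\) from Theorem~\ref{thm:main}. Since \(A\) is infinite, so is \(H\), and hence so is \(H\cap gHg^{-1}\) for every \(g\in\Gamma\). A subgroup of an acylindrically hyperbolic group with this last property is acylindrically hyperbolic \cite[Corollary~1.5]{Osin}, and in particular non-amenable. This settles the first case.

If \(\Gamma\le\mathrm{GL}_d(\C)\), then \(H\) is virtually solvable by the Tits alternative \cite{Tits}. The identity component of its Zariski closure is solvable. It depends only on the commensurability class of \(H\), so it is normalized by \(\Gamma\). Its intersection with \(\Gamma\) is an infinite solvable normal subgroup.
\end{proof}

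\section{Approximate groups of subexponential growth}

In this section we prove Theorem~\ref{thm:sym}, and then show that it cannot be stated in terms of the ambient growth of \(H\). The task is to prove that the solvable Lie group \(Q\) of Section~\ref{sec:main} has polynomial growth. For finitely generated dense subgroups this is close to the local growth theorem of Breuillard and Gelander \cite{BG07}, and like them we work with affine maps. The group \(H\) need not be finitely generated, so we give a separate argument.

\subsection{Digit expansions}
We use \cite[Lemma~2.1]{BG07}: if \(I\) is an infinite subset of a finitely generated integral domain \(R\), then \(R\) embeds in a local field in which \(I\) is unbounded.

\begin{lemma}\label{lem:digits}
Let \(P\subseteq\C\) be infinite and contain an element \(\alpha\) with \(|\alpha|\ge2\). For every \(m\ge2\) there are \(\beta\in P\) and \(D\subseteq P\) with \(|D|=m\) such that, for each \(n\), the \(m^n\) sums \(\sum_{i<n}d_i\beta^i\) with \(d_i\in D\) are distinct.
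\end{lemma}

\begin{proof}
Suppose first that \(P\) spans an infinite-dimensional space over \(\Q(\alpha)\). Take \(\beta=\alpha\), and take \(D\) linearly independent over \(\Q(\alpha)\). The difference of two sums is \(\sum_{d\in D}d\,p_d(\alpha)\), where the polynomials \(p_d\) have coefficients in \(\{0,\pm1\}\). They are all zero only if the digit sequences agree. A non-zero polynomial of this kind has no root of modulus at least \(2\), so the sums are distinct.

Otherwise the field \(\Q(P)\) is finitely generated. Choose any \(D\subseteq P\) of size \(m\), and put \(E=(D-D)\setminus\{0\}\). Suppose that no \(\beta\in P\) works. Then every \(\beta\in P\) is a root of a non-zero polynomial with coefficients in \(E\cup\{0\}\). Let \(R_0\) be a finitely generated ring with fraction field \(\Q(P)\) that contains the elements of \(E\) and their inverses. Then \(P\) lies in the normalization \(R\) of \(R_0\), which is again finitely generated \cite[Chapter~12]{Mat}. So \(P\) is unbounded for some absolute value \(|\cdot|_v\) on \(R\). But every root of a polynomial as above satisfies
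\[
        |\beta|_v\le1+\max_{e,e'\in E}|e|_v/|e'|_v,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sym}}
Let \(A\) be an approximate group with \(\omega_-(A)=0\), and keep \(L\), \(O\), \(H\) and \(q:H\to Q\) from Section~\ref{sec:main}. Now \(\Gamma=\bigcup_kA^k\) and \(\pi^{-1}(O)\subseteq A^4\). Every compact subset of \(L\) is covered by finitely many sets \(O\pi(g)\) with \(g\in\Gamma\), and the map \(L_1\to Q\) is proper. Consequently
\begin{equation}\label{eq:proper}
 \text{for every compact }Y\subseteq Q\text{ there is }k\text{ with }q^{-1}(Y)\subseteq A^k.
\end{equation}

\begin{lemma}\label{lem:typeR}
For every \(u\in Q\), all eigenvalues of \(\Ad(u)\) have modulus one.
\end{lemma}

\begin{proof}
Suppose not. We first construct an affine action of \(Q\). Let \(\mathfrak q\) be its Lie algebra and let \(\mathfrak n=[\mathfrak q,\mathfrak q]\otimes\C\), which is nilpotent. By Lie's theorem, the eigenvalues of \(\Ad\) are given by continuous characters \(Q\to\C^\times\). The action on \((\mathfrak q\otimes\C)/\mathfrak n\) is trivial, and every character occurring in \(\mathfrak n\) is a product of characters occurring in \(\mathfrak n/[\mathfrak n,\mathfrak n]\). So one of the latter, say \(\chi\), has \(|\chi|\not\equiv1\). The action on \(\mathfrak n/[\mathfrak n,\mathfrak n]\) is by commuting operators, so there is a non-zero linear form \(\ell\) on \(\mathfrak n\) with \(\ell\circ\Ad(u)=\chi(u)\ell\) for all \(u\).

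Choose \(x\in\mathfrak q\) with \(d\chi(x)\ne0\), and put \(b(u)=\ell(\Ad(u)x-x)\). Then \(b(uu')=\chi(u)b(u')+b(u)\), so
\[
        u\cdot z=\chi(u)z+b(u)
\]
defines an action of \(Q\) on \(\C\). Take \(y\in[\mathfrak q,\mathfrak q]\) with \(\ell(y)\neq0\). Then \(\chi(\exp sy)=1\) for all real \(s\), and the derivative of \(b(\exp sy)\) at \(s=0\) is \(-d\chi(x)\ell(y)\ne0\). So the image of \(Q\) in the affine group contains a non-trivial translation and is non-abelian.

We regard \(\chi\) and \(b\) as functions on \(H\) through \(q\). By density, some commutator \(\tau\in H\) acts as \(z\mapsto z+c\) with \(c\neq0\), and some \(t\in H\) has \(|\chi(t)|\ge2\). Let \(Y\) be a compact neighborhood of the identity in \(Q\) containing \(q(t)\) and \(q(\tau)\). By \eqref{eq:proper}, \(E=q^{-1}(Y)\) lies in some \(A^k\). The set \(P=\chi(E)\) is infinite, since \(Q\) is connected, \(\chi\) is non-trivial and \(q(H)\) is dense.

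Apply Lemma~\ref{lem:digits} with \(m>K^{4k}\). Choose \(h\in E\) with \(\chi(h)=\beta\), and for \(d\in D\) choose \(g_d\in E\) with \(\chi(g_d)=d\). The element
\[
        w_d=g_d\tau g_d^{-1}h\in A^{4k}
\]
acts as \(z\mapsto\beta z+b(h)+cd\). Hence \(w_{d_0}\cdots w_{d_{n-1}}\) sends \(0\) to \(\sum_{i<n}(b(h)+cd_i)\beta^i\), and these \(m^n\) points are distinct. Proposition~\ref{prop:count}, applied to \(W=\{w_d:d\in D\}\), gives \(\omega_-(A)>0\). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
A connected Lie group with the property in Lemma~\ref{lem:typeR} has polynomial volume growth, by the theorem of Guivarc'h and Jenkins \cite{Gui,Jen}. Let \(S\subseteq H\cap B_r\), and let \(Y\) be a compact symmetric neighborhood of the identity in \(Q\) containing \(q(S)\). Choose \(k\) with \(q^{-1}(Y^2)\subseteq A^k\).

Let \(T\subseteq S^n\) be maximal such that the sets \(q(t)Y\), \(t\in T\), are pairwise disjoint. They lie in \(Y^{n+1}\), so \(|T|\le C_1n^{C_1}\) for a constant \(C_1\). For every \(g\in S^n\) there is \(t\in T\) with \(q(t^{-1}g)\in Y^2\), and then \(t^{-1}g\in A^k\cap B_{2rn}\). By \eqref{eq:powers},
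\[
        |S^n|\le C_1n^{C_1}K^k\,|A_{2rn+kr_X}|,
\]
which is the required estimate. The limit of \(\frac1n\log|S^n|\) exists by submultiplicativity, and it is zero because \(\omega_-(A)=0\). The last assertion of the theorem follows from Gromov's theorem on groups of polynomial growth \cite{Gro}.
\end{proof}

\subsection{Slow growth need not come from a subgroup}

\begin{proposition}\label{prop:example}
There are a polycyclic group \(G\) and an approximate group \(A\) generating \(G\), with \(|A\cap B_n|=O(n^2)\), such that every subgroup with finitely many cosets covering \(A\) has positive exponential growth in \(G\).
\end{proposition}

\begin{proof}
The polynomial \(x^4-x^3-x^2-x+1\) is irreducible. Its roots are \(\theta=1.72\ldots\), \(\theta^{-1}\), and two numbers of modulus one. Let \(T\) be its companion matrix, and let \(G=\Z^4\rtimes_T\langle t\rangle\). Write \(\R^4=E\oplus E'\) as a sum of \(T\)-invariant planes, with projections \(p\) and \(p'\), where \(T\) acts on \(E\) as a rotation. Fix a norm for which \(T|_E\) is an isometry. With \(e_1,\dots,e_4\) the standard basis, put
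\[
 \Lambda=\{v\in\Z^4:\|p'(v)\|\le1\},\qquad A=\Lambda\cup\{t^{\pm1},\pm e_1,\dots,\pm e_4\}.
\]
Every subset of \(\Z^4\) on which \(p'\) is bounded is covered by finitely many translates of \(\Lambda\). Applying this to \(\Lambda+\Lambda\), \(\Lambda\pm e_i\) and \(T^{\pm1}\Lambda\) shows that \(A\) is an approximate group. Since \(T|_E\) is an isometry, \(\|p(v)\|=O(|v|)\) for \(v\in\Z^4\). Hence \(|A\cap B_n|=O(n^2)\).

No proper rational subspace \(W\) contains \(E\), for otherwise \(\bigcap_iT^iW\) would contradict irreducibility. So \(E\) is dense in the torus \(\R^4/\Z^4\). By compactness of the torus, \(E\) lies within bounded distance of \(\Lambda\).

Suppose that finitely many cosets of a subgroup \(H\) cover \(A\). Then \(E\) lies within bounded distance of the real span of \(H\cap\Z^4\), and is therefore contained in it. It follows that \(H\supseteq k\Z^4\) for some \(k\ge1\). The vectors \(\sum_{i<n}\varepsilon_iT^{2i}(ke_1)\), with \(\varepsilon_i\in\{0,1\}\), lie in \(H\) and have word length \(O(n)\). They are distinct: a non-zero polynomial with coefficients in \(\{0,\pm1\}\) does not vanish at \(\theta^2>2\), so by irreducibility its value at \(T^2\) is invertible.
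\end{proof}

\section{Growth rates in acylindrically hyperbolic groups}

This section is independent of the previous two. We first deduce Theorem~\ref{thm:rate} from Theorem~\ref{thm:free}.

\begin{proof}[Proof of Theorem~\ref{thm:rate} assuming Theorem~\ref{thm:free}]
Apply Theorem~\ref{thm:free} to \(M=\bigcup_kA^k\), and choose \(k,r\ge1\) with \(F\subseteq A^k\cap B_r\). For \(U=A_n\) we obtain a basis \(W\subseteq A^{k+1}\cap B_{n+r}\) of a free semigroup, with \(|W|\ge c|A_n|\). Proposition~\ref{prop:count} gives
\[
        \log(c|A_n|)-(k+1)\log K\le\omega_-(A)\bigl(n+r+(k+1)r_X\bigr).
\]
Thus \(|A_n|\le Ce^{\omega_-(A)n}\), with \(C\) independent of \(n\). This shows that the upper limit of \(\frac1n\log|A_n|\) is at most the lower limit, so \(\omega(A)\) exists. If \(\omega(A)=0\), then \(|A|\le C\).
\end{proof}

The idea behind Theorem~\ref{thm:free} is easiest to see in a tree. Each point of a finite set \(V\) has two outgoing directions. Charge each direction that contains a point of \(V\) to a first such point. No point is charged twice, so at least \(|V|\) directions contain no point of \(V\), and these directions are pairwise disjoint. We carry this out in a hyperbolic space, with constants that do not depend on \(|V|\).

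\subsection{Gromov products and chains}
Let \(\Gamma\) and \(M\) be as in Theorem~\ref{thm:free}, let \((\Omega,d)\) be the geodesic hyperbolic space acted on, and fix \(o\in\Omega\). For \(x,y\in\Gamma\), we now write
\[
 \|x\|=d(o,xo),\qquad\rho(x,y)=\|x^{-1}y\|,\qquad
 (x\mid y)=\tfrac12\bigl(\|x\|+\|y\|-\rho(x,y)\bigr).
\]
Hyperbolicity gives \(\delta\ge0\) such that
\begin{equation}\label{eq:hyp}
        (x\mid z)\ge\min\{(x\mid y),(y\mid z)\}-\delta\qquad(x,y,z\in\Gamma).
\end{equation}
Acylindricity means that for every \(r\) there are \(R_0\) and \(N_0\) such that, if two points of \(\Omega\) are at distance at least \(R_0\), then at most \(N_0\) elements move each of them by at most \(r\).

We use the following standard consequences of \cite[Theorem~1.1]{Osin}. Two loxodromic elements have equal or disjoint pairs of fixed points on \(\partial\Omega\), and the stabilizer of such a pair is virtually cyclic.

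\begin{lemma}[Four directions]\label{lem:directions}
There are \(\kappa>\delta\) and elements \(f_{j,n}\in M\), for \(1\le j\le4\) and \(n\ge1\), with \(\|f_{j,n}\|\to\infty\) as \(n\to\infty\), such that for every \(n\):
\begin{enumerate}
\item \((f_{i,n}\mid f_{j,n})\le\kappa\) for \(i\ne j\);
\item for every \(g\in\Gamma\), at most one \(j\) has \((g\mid f_{j,n})>\kappa\), and at most one \(j\) has \((g\mid f_{j,n}^{-1})>\kappa\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(h\in M\) be loxodromic, with fixed points \(h^\pm\). Since \(M\) generates \(\Gamma\), some \(a\in M\) does not preserve \(\{h^+,h^-\}\). Then neither \(ah^+\) nor \(a^{-1}h^-\) belongs to this pair. Put \(f_{j,n}=h^jah^nah^j\). As \(n\to\infty\),
\[
        f_{j,n}o\to h^jah^+,\qquad f_{j,n}^{-1}o\to h^{-j}a^{-1}h^-.
\]
Non-trivial powers of \(h\) fix only \(h^\pm\), so each of these two families consists of four distinct boundary points. Hence \((f_{i,n}\mid f_{j,n})\) and \((f_{i,n}^{-1}\mid f_{j,n}^{-1})\) are bounded by a constant \(C_0\), for all \(n\) and \(i\neq j\). By \eqref{eq:hyp}, \(\kappa=C_0+\delta+1\) works.
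\end{proof}

It is convenient to use the quantity
\[
        \sigma(x,y)=\|x\|-(x\mid y),
\]
which is roughly the distance from \(xo\) to a geodesic from \(o\) to \(yo\). From the definitions,
\begin{equation}\label{eq:sigma}
 0\le\sigma(x,y)\le\rho(x,y)=\|y\|-\|x\|+2\sigma(x,y),\qquad
 \sigma(x,xg)=(x^{-1}\mid g).
\end{equation}

\begin{lemma}\label{lem:sigma}
Let \(x,y,z\in\Gamma\) and \(s,s'\ge0\).
\begin{enumerate}
\item If \(\sigma(x,y)\le s\), \(\sigma(y,z)\le s'\) and \(\|y\|-s'\ge\|x\|\), then \(\sigma(x,z)\le s+\delta\).
\item If \(\sigma(x,z)\le s\), \(\sigma(y,z)\le s'\) and \(\|y\|-s'\ge\|x\|\), then \(\sigma(x,y)\le s+\delta\).
\item If \(\sigma(x,z)\le s\) and \(\sigma(y,z)\le s\), then \(\rho(x,y)\le\bigl|\|x\|-\|y\|\bigr|+2s+2\delta\).
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (2) we have \((y\mid z)\ge\|x\|\), and \eqref{eq:hyp} gives the claim. In (3), \eqref{eq:hyp} gives \((x\mid y)\ge\min\{\|x\|,\|y\|\}-s-\delta\).
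\end{proof}

Call \(x_1,\dots,x_m\) a \emph{chain} if \(\sigma(x_k,x_{k+1})\le2\kappa\) and \(\|x_{k+1}\|\ge\|x_k\|+3\kappa\) for all \(k<m\).

\begin{lemma}[Chains]\label{lem:chain}
\leavevmode
\begin{enumerate}
\item In a chain, \(\sigma(x_k,x_m)\le3\kappa\) for every \(k\).
\item If \(\|g_k\|\ge20\kappa\) and \((g_k^{-1}\mid g_{k+1})\le\kappa\) for all \(k\), then the products \(x_k=g_1\cdots g_k\) form a chain.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by downward induction on \(k\) from Lemma~\ref{lem:sigma}(1), with \(s=2\kappa\) and \(s'=3\kappa\).

For (2), we show by induction that \((x_k^{-1}\mid g_{k+1})\le2\kappa\). This is given for \(k=1\). For \(k>1\),
\[
        (g_k^{-1}\mid x_k^{-1})=\|g_k\|-(x_{k-1}^{-1}\mid g_k)\ge18\kappa.
\]
Since \((g_k^{-1}\mid g_{k+1})\le\kappa\), inequality \eqref{eq:hyp} forces \((x_k^{-1}\mid g_{k+1})\le\kappa+\delta\). By \eqref{eq:sigma}, \(\sigma(x_k,x_{k+1})\le2\kappa\) and \(\|x_{k+1}\|\ge\|x_k\|+16\kappa\).
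\end{proof}

\subsection{Passing to a separated set}
Fix \(n\) so that the four elements \(f_j=f_{j,n}\) have \(\|f_j\|\ge20\kappa\), and put
\[
        R=\max_j\|f_j\|+20\kappa.
\]
Let \(R_0,N_0\) be the acylindricity constants for \(r=R+8\kappa\). Fix \(n'\) so that \(e_1=f_{1,n'}\) and \(e_2=f_{2,n'}\) have \(\|e_l\|\ge\max\{R_0,R+2\kappa\}\). We will prove Theorem~\ref{thm:free} with
\[
        F=\{e_lf_j:1\le l\le2,\ 1\le j\le4\},\qquad c=\frac1{24N_0}.
\]

\begin{lemma}\label{lem:separate}
For every finite non-empty \(U\subseteq\Gamma\) there are \(e\in\{e_1,e_2\}\), a set \(V\subseteq Ue\) with \(|V|\ge|U|/(12N_0)\), and a two-element set \(J\subseteq\{1,2,3,4\}\) such that:
\begin{enumerate}
\item \(\|v\|\ge20\kappa\) for all \(v\in V\), and \(\rho(v,v')>R\) for distinct \(v,v'\in V\);
\item \((v^{-1}\mid f_j)\le\kappa\) and \((f_j^{-1}\mid v)\le\kappa\) for all \(v\in V\) and \(j\in J\).
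\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:directions}, there is \(e\in\{e_1,e_2\}\) such that \(U_1=\{u\in U:(u^{-1}\mid e)\le\kappa\}\) contains at least half of \(U\). For \(u\in U_1\) we have \(\sigma(u,ue)\le\kappa\) and
\[
        \|u\|+\|e\|-2\kappa\le\|ue\|\le\|u\|+\|e\|.
\]
In particular, \(\|ue\|\ge\|u\|+R\ge20\kappa\).

Suppose that \(u,u'\in U_1\) and \(\rho(ue,u'e)\le R\). Then \(\sigma(ue,u'e)\le R\), so Lemma~\ref{lem:sigma}(1) gives \(\sigma(u,u'e)\le2\kappa\). Also \(\sigma(u',u'e)\le\kappa\) and \(\bigl|\|u\|-\|u'\|\bigr|\le R+2\kappa\). By Lemma~\ref{lem:sigma}(3), \(\rho(u,u')\le R+8\kappa\). Thus \(u^{-1}u'\) moves both \(o\) and \(eo\) by at most \(R+8\kappa\), and for given \(u\) there are at most \(N_0\) such \(u'\). A greedy choice gives a subset of \(U_1e\) of size at least \(|U_1|/N_0\) satisfying (1).

By Lemma~\ref{lem:directions}, each \(v\) in this subset satisfies the inequalities in (2) for at least two indices \(j\). There are six pairs of indices, so one pair serves at least a sixth of the subset.
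\end{proof}

\subsection{Counting blocked directions}
Fix \(V\) and \(J\) as in Lemma~\ref{lem:separate}. For \(v\in V\) and \(j\in J\),
\begin{equation}\label{eq:step}
 \sigma(v,vf_j)\le\kappa,\qquad\|v\|+18\kappa\le\|vf_j\|\le\|v\|+R-20\kappa.
\end{equation}

\begin{lemma}\label{lem:shadows}
Let \(v\in V\), \(j\in J\) and \(y\in\Gamma\).
\begin{enumerate}
\item If \(\sigma(vf_j,y)\le5\kappa\), then \(\sigma(v,y)\le2\kappa\).
\item Given \(v\) and \(y\), at most one \(j\in J\) has \(\sigma(vf_j,y)\le5\kappa\).
\item Let \(v'\in V\setminus\{v\}\) with \(\|v'\|\ge\|v\|\). If \(\sigma(v',y)\le3\kappa\) and \(\sigma(vf_j,y)\le s\le4\kappa\), then \(\sigma(vf_j,v')\le s+\kappa\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:step} and Lemma~\ref{lem:sigma}(1).

If two indices \(i\ne j\) satisfied the inequality in (2), then \eqref{eq:hyp} and \eqref{eq:step} would give \((vf_i\mid vf_j)\ge\|v\|+12\kappa\). However, the triangle inequality gives
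\[
        (vf_i\mid vf_j)\le\|v\|+(f_i\mid f_j)\le\|v\|+\kappa.
\]

For (3), part (1) and Lemma~\ref{lem:sigma}(3) give \(R<\rho(v,v')\le\|v'\|-\|v\|+8\kappa\). By \eqref{eq:step}, \(\|v'\|-3\kappa\ge\|vf_j\|\). Now apply Lemma~\ref{lem:sigma}(2).
\end{proof}

Call a pair \((v,j)\in V\times J\) \emph{blocked} if \(\sigma(vf_j,y)\le4\kappa\) for some \(y\in V\setminus\{v\}\).

\begin{lemma}\label{lem:blocked}
At most \(|V|\) pairs are blocked.
\end{lemma}

\begin{proof}
Call \(v\in V\) an \emph{ancestor} of \(y\in V\) if \(v\ne y\) and \(\sigma(v,y)\le2\kappa\). In that case \eqref{eq:sigma} gives
\[
        \|y\|>\|v\|+R-4\kappa\ge\|v\|+3\kappa.
\]
If \(y\) has an ancestor, choose one, \(p(y)\), with \(\|p(y)\|\) maximal. Say that \(y\) \emph{marks} the pair \((p(y),j)\) if \(\sigma(p(y)f_j,y)\le5\kappa\). By Lemma~\ref{lem:shadows}(2), each \(y\) marks at most one pair. It therefore suffices to show that every blocked pair is marked.

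Let \(y_0\in V\setminus\{v\}\) satisfy \(\sigma(vf_j,y_0)\le4\kappa\). Suppose that we have found \(y_0,\dots,y_k\in V\setminus\{v\}\) with \(y_{l+1}=p(y_l)\) for \(l<k\), and with
\[
        \sigma(vf_j,y_k)\le5\kappa.
\]
By Lemma~\ref{lem:shadows}(1), \(v\) is an ancestor of \(y_k\). So \(y_{k+1}=p(y_k)\) exists, and \(\|y_{k+1}\|\ge\|v\|\). If \(y_{k+1}=v\), then \(y_k\) marks \((v,j)\). Otherwise, since \(y_{k+1},y_k,\dots,y_0\) is a chain, Lemma~\ref{lem:chain}(1) gives \(\sigma(y_{k+1},y_0)\le3\kappa\). Lemma~\ref{lem:shadows}(3), with \(y=y_0\) and \(s=4\kappa\), then gives \(\sigma(vf_j,y_{k+1})\le5\kappa\), and we can continue. The numbers \(\|y_k\|\) strictly decrease and \(V\) is finite, so the process stops, and \((v,j)\) is marked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Take \(e\), \(V\) and \(J\) from Lemma~\ref{lem:separate}. By Lemma~\ref{lem:blocked}, at least \(|V|\) of the \(2|V|\) pairs are not blocked. So for some \(j\in J\), the set \(V'\) of those \(v\) with \((v,j)\) not blocked has
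\[
        |V'|\ge|V|/2\ge c|U|.
\]
Put \(U'=V'e^{-1}\subseteq U\) and \(f=ef_j\in F\), so that \(U'f=V'f_j\).

The sets \(\mathcal O_v=\{y\in\Gamma:\sigma(vf_j,y)\le3\kappa\}\), for \(v\in V'\), are pairwise disjoint. Indeed, suppose that \(y\in\mathcal O_v\cap\mathcal O_{v'}\) with \(v\ne v'\) and \(\|v\|\le\|v'\|\). Lemma~\ref{lem:shadows}(1) gives \(\sigma(v',y)\le2\kappa\), and Lemma~\ref{lem:shadows}(3) then gives \(\sigma(vf_j,v')\le4\kappa\). So \((v,j)\) is blocked, a contradiction.

Now let \(z=v_1f_jv_2f_j\cdots v_mf_j\), with \(m\ge1\) and all \(v_i\in V'\). By Lemmas~\ref{lem:separate} and~\ref{lem:chain}(2), the partial products of these \(2m\) factors form a chain. Hence \(z\ne1\), and \(z\in\mathcal O_{v_1}\) by Lemma~\ref{lem:chain}(1). So \(z\) determines \(v_1\). Cancelling \(v_1f_j\) and repeating, we see that \(z\) determines the whole word. Thus \(V'f_j\) freely generates a free semigroup.
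\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BG03} E.~Breuillard and T.~Gelander, On dense free subgroups of Lie groups, \emph{J. Algebra} 261 (2003).
\bibitem{BG07} E.~Breuillard and T.~Gelander, A topological Tits alternative, \emph{Ann. of Math.} 166 (2007).
\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, The structure of approximate groups, \emph{Publ. Math. IH\'ES} 116 (2012).
\bibitem{CG} Y.~Carri\`ere and \'E.~Ghys, Relations d'\'equivalence moyennables sur les groupes de Lie, \emph{C. R. Acad. Sci. Paris} 300 (1985).
\bibitem{CS} I.~Choi and D.~Seo, Percolation in acylindrically hyperbolic groups, arXiv:2508.08932.
\bibitem{Coo} M.~Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, \emph{Pacific J. Math.} 159 (1993).
\bibitem{CHT} M.~Cordes, T.~Hartnick and V.~Toni\'c, Foundations of geometric approximate group theory, arXiv:2012.15303.
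\bibitem{DY} L.~Ding and W.~Yang, Sublinear projection tracking in acylindrically hyperbolic groups, arXiv:2607.25555.
\bibitem{Fuj} K.~Fujiwara, The rates of growth in an acylindrically hyperbolic group, arXiv:2103.01430.
\bibitem{FS} K.~Fujiwara and Z.~Sela, The rates of growth in a hyperbolic group, \emph{Invent. Math.} 233 (2023).
\bibitem{Gri} R.~Grigorchuk, Milnor's problem on the growth of groups and its consequences, arXiv:1111.0512.
\bibitem{Gro} M.~Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981).
\bibitem{Gui} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973).
\bibitem{Hru} E.~Hrushovski, Stable group theory and approximate subgroups, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{Hut} T.~Hutchcroft, Percolation on hyperbolic graphs, \emph{Geom. Funct. Anal.} 29 (2019).
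\bibitem{Jen} J.~W.~Jenkins, Growth of connected locally compact groups, \emph{J. Funct. Anal.} 12 (1973).
\bibitem{Kes} H.~Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.} 92 (1959); Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).
\bibitem{Mac} S.~Machado, Closed approximate subgroups: compactness, amenability and approximate lattices, arXiv:2011.01829.
\bibitem{MW} J.-C.~Massicot and F.~O.~Wagner, Approximate subgroups, \emph{J. \'Ec. polytech. Math.} 2 (2015).
\bibitem{Mat} H.~Matsumura, \emph{Commutative Algebra}, second edition, Benjamin/Cummings, 1980.
\bibitem{Osin} D.~Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem{SY} M.~Saks and G.~Yehuda, Growth of approximate groups in hyperbolic groups, arXiv:2606.13632.
\bibitem{San} T.~Sanders, On a nonabelian Balog--Szemer\'edi-type lemma, \emph{J. Aust. Math. Soc.} 89 (2010).
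\bibitem{Sch} E.~Schesler, The relative exponential growth rate of subgroups of acylindrically hyperbolic groups, \emph{J. Group Theory} 25 (2022).
\bibitem{Tao} T.~Tao, \emph{Hilbert's Fifth Problem and Related Topics}, Amer. Math. Soc., 2014.
\bibitem{Tits} J.~Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972).
\bibitem{Wea} I.~Weaver, Patterson--Sullivan theory for approximate groups, arXiv:2611.32836.
\bibitem{Yang} W.~Yang, Statistically convex-cocompact actions of groups with contracting elements, \emph{Int. Math. Res. Not.} (2019).
\end{thebibliography}

\end{document}
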